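# Goldfeld's conjecture in even sign and a 2-converse theorem for modular forms of any weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a newform of even weight and trivial character. Suppose that its Hecke field has an unramified prime above 2 at which the residual representation is absolutely irreducible with full trace field. We prove that 100% of the quadratic twists of $f$ with root number $+1$ have nonzero central value. We deduce this from two further results: a rank zero converse theorem at the prime 2, and the theorem that 100% of twists have Selmer rank at most one.

## 1. Introduction

Let $f=\sum a_nq^n\in S_{2k}(\Gamma_0(N))$, $k\ge1$, be a newform. Let $\lambda$ be a prime of its Hecke field, and $V$ the self-dual twist of its $\lambda$-adic representation. The Bloch–Kato conjecture predicts
$$\operatorname{ord}_{s=k}L(f,s)=\dim H^1_f(\mathbb Q,V).$$
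Goldfeld's conjecture, in its form for newforms, predicts that for almost all quadratic twists this number is as small as the root number allows.

**Known results.** Kato [Ka] proved that $L(f,k)\ne0$ implies $H^1_f(\mathbb Q,V)=0$. Converses at odd primes are due to Skinner–Urban [SU] and Fouquet–Wan [FW]. Building on [SU], Longo–Pati–Vigni [LPV] proved Kolyvagin's conjecture in weight at least 4 for ordinary $p>2k+1$. They deduced parity theorems and conditional rank one converse theorems. All these results exclude $p=2$, which is the prime at which Selmer groups of quadratic twists can be compared.

For elliptic curves, Smith [Sm1–3] proved that 100% of twists have $2^\infty$-Selmer corank at most one. OpenAI [OA] has announced the 2-converse, and hence Goldfeld's conjecture, for elliptic curves. Burungale–Tian [BT] give a proof of the rank zero case for curves with abelian 2-division field, and had earlier treated the CM case.

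For a general newform, the best general results we know give $\gg Y/\log Y$ nonvanishing twists up to $Y$ [OS], or $\gg Y/(\log Y)^{1-\alpha}$ in the non-Eisenstein case [On]. A positive proportion was known only under GRH or in special cases, such as those with an Eisenstein congruence modulo 3. Smith's distribution theorem [Sm2, Theorem 2.14] excludes extra endomorphisms, so it does not apply when the coefficient field of $V$ is larger than $\mathbb Q_2$.

**New results.** We make one hypothesis.

**(H)** *The prime $\lambda$ divides 2 and is unramified over $\mathbb Q$. The residual representation is absolutely irreducible, and its traces generate the residue field of $\lambda$.*

Below, $D$ runs over squarefree integers ordered by $|D|$, and $\chi_D$ is the character of $\mathbb Q(\sqrt D)$.

**Theorem A.** *Assume (H) for some $\lambda$. Then $L(f\otimes\chi_D,k)\neq0$ for a subset of natural density one of those $D$ for which $f\otimes\chi_D$ has root number $+1$.*

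**Theorem B.** *Assume (H), and that $f$ has root number $+1$. Then $\dim H^1_f(\mathbb Q,V)$ is even, and it is zero if and only if $L(f,k)\ne0$.*

**Theorem C.** *Assume (H). Then $\dim H^1_f(\mathbb Q,V\otimes\chi_D)\le1$ for a set of $D$ of natural density one.*

Since (H) is invariant under quadratic twist, B and C imply A. Theorem A has three immediate consequences.

- By Kato's theorem, the Bloch–Kato rank equality holds at every prime for 100% of the even twists.
- If $k=1$, then by Kolyvagin–Logachev 100% of the even twists of the abelian variety $A_f$, of any dimension, have finite Mordell–Weil and Tate–Shafarevich groups.
- Any finitely many newforms with root number $+1$ that satisfy (H) have a positive proportion of simultaneously nonvanishing twists.

Hypothesis (H) holds for every rational newform of squarefree level with an odd $a_\ell$, $\ell\nmid 2N$. An example is $q-5q^2-7q^3+\cdots$, of weight 4 and level 13. It also holds for the Jacobian of $X_0^+(67)$, where the residual image is $\mathrm{SL}_2(\mathbb F_4)$. We prove nothing about central derivatives, or about forms that fail (H), such as those of level one.

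**Method and credit.** From [OA], as explained in [BT], we take the plan for Theorem B. One interpolates the ratio of $L$-value to Selmer order over a group of twists, takes its least valuation, and moves that minimum by group ring congruences. Multiplying a half-integral weight form by $\theta\equiv1\pmod 2$ goes back to [OS]. The patching in §4 is modelled on [Sw]. The variation of Cassels–Tate pairings under twist follows ideas of Morgan [Mo], and the boxes of §7 come from [Sm1].

Three arguments are new.

- Section 4 proves an integral Euler system bound at 2 by making an $H^2$ pseudo-null, without Kolyvagin derivatives.
- Sections 5–6 exploit the congruence $T(\ell^2)\equiv T_\ell^2 \pmod 2$.
- Section 7 gives a short counting argument that is valid for any unramified coefficient ring.

## 2. Selmer groups of twists

Let $O$ be the completed valuation ring at $\lambda$ and $\mathbb F=O/2O$. Let $\operatorname{ord}$ be the valuation of $O$, extended to $\overline{\mathbb Q}$. Fix a stable lattice $T\subset V$, with its perfect alternating pairing $T\times T\to O(1)$. Put $\bar T=T/2T$ and $T_D=T\otimes\chi_D$.

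Let $\Gamma\subset\mathrm{SL}_2(\mathbb F)$ be the image of $G_{\mathbb Q}$. By (H), the map $\mathbb F_2[\Gamma]\to\operatorname{End}_{\mathbb F}\bar T$ is onto. By Dickson's theorem, either $\Gamma$ is dihedral of order twice an odd number, or $\Gamma=\mathrm{SL}_2(\mathbb F)$ with $|\mathbb F|\ge4$.

Call $\sigma\in G_{\mathbb Q}$ *silent* if $\bar T^\sigma=0$, and *active* otherwise. Silent elements have nonzero trace and odd order in $\Gamma$. Active elements have trace zero and order at most 2.

Fix a finite set $S$ of places containing $\infty$ and the primes dividing $2N$. For a prime $\ell\notin S$ put $t(\ell)=\dim\bar T^{\mathrm{Frob}_\ell}$, and extend $t$ additively to squarefree integers. A positive squarefree integer prime to $S$ is *silent* if $t$ vanishes on it. At a silent prime, every iterated extension of copies of $\bar T$ has vanishing local cohomology.

Let $\mathcal D$ be the group, modulo squares, of squarefree integers that are squares at all places of $S$. For $D\in\mathcal D$, let $\mathcal D(D)$ be the subgroup of elements that are also squares at all $p\mid D$. Let $\mathcal S(D)$ be the subgroup of silent elements of $\mathcal D(D)$.

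Write $\mathrm{Sel}(D)=H^1_f(\mathbb Q,V_D/T_D)$, and put
$$W(D)=\mathrm{Sel}(D)[2]\subset H^1(\mathbb Q,\bar T),\qquad r(D)=\dim W(D).$$
For $D\in\mathcal D$ put $s(D)=\operatorname{length}\mathrm{Sel}(D)+t(D)$, which may be infinite.

By purity, $V_D$ has no local cohomology at finite places, except that $H^1(\mathbb Q_2,V_D)$ has dimension 2. Its subspace $H^1_f=H^1_g$ has dimension 1.

The space $W(D)$ is cut out by the images $L_v(D)$ of $H^1_f(\mathbb Q_v,T_D)$. These are self-dual, and depend only on the square class of $D$ at $v$. Let $p\notin S$. If $p\nmid D$, then $L_p(D)$ is the unramified subspace, of dimension $t(p)$. If $p\mid D$, it is the image of $H^0(\mathbb Q_p,V_D/T_D)=\bar T^{\mathrm{Frob}_p}$. Since inertia acts by $-1$, this image is complementary to the unramified subspace.

Let $c\in H^1(\Gamma,\bar T)$ be the class of the torsor of quadratic refinements of $\operatorname{Tr}_{\mathbb F/\mathbb F_2}\langle\,,\rangle$.

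**Lemma 2.1.** *The space $P=H^1(\Gamma,\bar T)$ equals $\mathbb Fc$, and $c=0$ exactly when $\Gamma$ is dihedral. The class $c$ vanishes on cyclic subgroups, and $c\cup c=0$ in $H^2(\Gamma,\mathbb F)$.*

*Proof.* Restriction to a Sylow 2-subgroup $U$ is injective, and $\bar T$ is free over any subgroup of order 2. This settles the dihedral case and the claim about cyclic subgroups.

Otherwise $U=\{u_a\}$ is the upper unipotent group. As $u_a^2=1$, a cocycle on $U$ takes values in the fixed line $\mathbb Fe_1$, so $c\cup c=0$. Invariance under the diagonal torus leaves only multiples of $u_a\mapsto\sqrt a\,e_1$, so $\dim P\le1$. Finally $c\neq0$: the group $\Gamma$ is transitive on nonzero vectors, and no quadratic refinement is constant on them. ∎

We often use Sah's lemma: if $z$ is central in a group, then $z-1$ kills its cohomology.

**Lemma 2.2.** *Let $L$ be the compositum of $\mathbb Q(\bar T)$ and a multiquadratic field. A class in $H^1(\mathbb Q,\bar T)$ that vanishes on $G_L$ lies in $P$. If $Y\subset H^1(\mathbb Q,\bar T)$ is finite-dimensional and $Y\cap P=0$, then evaluation $G_L\to\operatorname{Hom}_{\mathbb F}(Y,\bar T)$ is onto.*

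*Proof.* The first claim is inflation–restriction for the central extension $\mathrm{Gal}(L/\mathbb Q)\to\Gamma$. The image of $G_L$ is stable under $\mathbb F_2[\Gamma]$, hence under $\operatorname{End}_{\mathbb F}\bar T$. It therefore equals $\operatorname{Hom}(Y/Y_0,\bar T)$ for a subspace $Y_0$, and $Y_0=0$ by the first claim. ∎

**Lemma 2.3.** *For $p\notin S$ there is a quadratic form $Q_p$ on $H^1(\mathbb Q_p,\bar T)$, with polar form the Tate pairing, for which every $L_p(D)$ is maximal isotropic. If a global class $x$ lies in $L_v(D)$ for all $v\in S$, then $\sum_{p\notin S}Q_p(x)=0$.*

*Proof.* We follow [PR]. Give $T/4\times(O/4)(1)$ the group law $(x,a)(y,b)=(x+y,a+b+\langle x,y\rangle)$, and divide by the central subgroup $\{(2x,0)\}$. The result is a central extension of $\bar T$ on which $-1\in\operatorname{Aut}T$ acts trivially. It is therefore the same for every $T_D$.

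Its connecting maps $\tilde Q_v:H^1(\mathbb Q_v,\bar T)\to O/4$ have polar form $2x\cup y$, and they sum to zero on global classes. If $x$ lifts to $\tilde x\in H^1_f(\mathbb Q_v,T_D)$, then $\tilde Q_v(x)=\tilde x\cup\tilde x=0$. For $p\notin S$ there are two complementary subspaces of such classes. Hence $\tilde Q_p=2Q_p$ with $Q_p$ as claimed. ∎

By [MS, Theorem 1.7], we have $c\in W(D)$ for all $D$, and the Cassels–Tate–Flach pairing satisfies $\mathrm{CT}(x,x)=\mathrm{CT}(x,c)$. This pairing is antisymmetric, and its kernel is the divisible subgroup. It is the trace of an $O$-bilinear pairing, whose restriction to $W(D)$ is a symmetric form $b_D$ with values in $\mathbb F$. Applying the identity to all multiples of $x$ gives $b_D(x,x)=b_D(x,c)^2$. In particular $b_D(c,c)\in\mathbb F_2$, and
$$\operatorname{corank}\mathrm{Sel}(D)\equiv r(D)+b_D(c,c)\pmod 2.\tag{2.1}$$

To see (2.1), let $X$ be $\mathrm{Sel}(D)$ modulo its divisible part. The module $2X$ has a nondegenerate alternating pairing, so $X$ has an even number of cyclic factors not killed by 2. The number of remaining factors is the rank of $b_D$. This rank has the parity of $b_D(c,c)$, because $b_D$ is alternating on $c^\perp$.

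Call $D\in\mathcal D$ *plain* if $b_D$ is nondegenerate, or equivalently if $s(D)=r(D)+t(D)$. For $n\in\mathcal D(D)$, the local conditions of $D$ and $Dn$ differ only at the primes of $n$. Hence $r(Dn)\geq r(D)-t(n)$, and
$$s(Dn)\ \ge\ t(D)+\max\{r(D),\ \dim P+t(n)\}.\tag{2.2}$$

## 3. Selmer complexes and silent primes

Let $T'$ be a quadratic twist of $T$, and $G$ the Galois group of a finite abelian 2-extension of $\mathbb Q$. Take finite sets $\Sigma\supset\Sigma_0\supset S$ such that everything is unramified outside $\Sigma$, and the places of $\Sigma_0$ split in the extension.

For $v\in\Sigma_0$ let $\mathcal F_v$ be $H^1_f(\mathbb Q_v,T')$ or $H^1(\mathbb Q_v,T')$; these differ only at 2. Let $U_v$ be the quotient of the cochain complex $C(G_v,T')$ by the 0-cochains and the 1-cocycles with class in $\mathcal F_v$. Its terms are $O$-flat.

For a finitely generated $O[G]$-module $A$, put $M=T'\otimes A$, with $G_{\mathbb Q}$ acting on $A$ by the inverse tautological character. Define
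$$C(A)=\operatorname{Cone}\Big(C(G_\Sigma,M)\to\bigoplus_{v\in\Sigma_0}U_v\otimes A\Big)[-1].$$
This is an exact functor of $A$. Poitou–Tate duality gives the following standard facts; see [Ne].

**(C1)** $H^1(C(A))$ is the subgroup of $H^1(G_\Sigma,M)$ cut out by the images of the $\mathcal F_v\otimes A$. Silent primes at which $M$ is unramified may be added to $\Sigma$ or removed from it.

**(C2)** $H^2(C(A))$ surjects onto $\bigoplus_{v\in\Sigma\setminus\Sigma_0}H^2(\mathbb Q_v,M)$. The kernel $H^2(C(A))^\circ$ is Pontryagin dual to the Selmer group of $M^*=\operatorname{Hom}(M,\mu_{2^\infty})$ for the orthogonal conditions. For finite $A$, the pairing is given by the Cassels–Tate formula [MS, §3]. Represent a class by a 2-cocycle $a$ and local cochains $b_v$ with $db_v=a$, and solve $d\epsilon=a\cup y$. The pairing with $y$ is $\sum_v\operatorname{inv}_v(b_v\cup y-\epsilon)$.

**(C3)** $H^i(C(\mathbb F))=0$ for $i\ne1,2$, since $H^0(\mathbb Q,\bar T)=0$ and $\infty\in\Sigma_0$. So $C(A)$ is obtained by tensoring with $A$ a minimal complex of free $O[G]$-modules in degrees 1 and 2. By the Euler characteristic formula, its matrix is square if $\mathcal F_2=H^1_f$, and otherwise has one more column than rows. When $G$ is enlarged, the new matrix can be chosen to lift the old one.

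Now let $A$ be killed by $2^j$. Let $M\times M'\to Z(1)$ be an equivariant pairing, with $Z$ a finite group killed by $2^j$. Let $x$ be a Selmer cocycle for $M$, and $y$ a cocycle on $G_\Sigma$ with values in $M'$ satisfying the orthogonal conditions.

Then $x\cup y$ is locally trivial, so $x\cup y=dw$ for some $w\in C^1(G_\Sigma,Z(1))$. For silent $\sigma$ fixing $\mu_{2^j}$, put
$$\beta_{x,y}(\sigma)=w(\sigma)-\langle(\sigma-1)^{-1}x(\sigma),\,y(\sigma)\rangle .$$

Let $\psi:G_{\mathbb Q}\to\mathbb Z/2^j$ be trivial on $G_v$ for all $v\in\Sigma$. Suppose its ramified primes are silent and totally ramified. Let $G_{\mathbb Q}$ act on $A[\varepsilon]/\varepsilon^2$ through the extra factor $1+\varepsilon\psi$. This gives a connecting map $\delta_\psi:H^1(C(A))\to H^2(C(A))^\circ$.

**Lemma 3.1.** *(a) We have $\langle\delta_\psi x,y\rangle=\sum_\ell\iota_\ell\,\beta_{x,y}(\mathrm{Frob}_\ell)$. Here $\ell$ runs over the ramified primes of $\psi$, and the $\iota_\ell:Z(1)\to Z$ are isomorphisms, equal to the identity if $j=1$.*

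*(b) If $g,h$ act trivially on $M$, $M'$ and $\mu_{2^j}$, then*
$$\beta_{x,y}(\sigma[g,h])-\beta_{x,y}(\sigma)=\langle x(h),y(g)\rangle-\langle x(g),y(h)\rangle .$$

*Proof.* (a) The class $\delta_\psi x$ is represented by $a=\psi\cup x$, with $b_v=0$ for $v\in\Sigma$. Take $\epsilon=-\psi\cup w$. The places of $\Sigma$ then contribute nothing. At a ramified $\ell$ write $x=dm$ and take $b_\ell=-\psi\cup m$. The contribution is $\operatorname{inv}_\ell(\psi\cup(w-m\cup y))$. Here $w-m\cup y$ is an unramified homomorphism with value $\beta_{x,y}(\mathrm{Frob}_\ell)$ at Frobenius, so (a) follows from local class field theory.

(b) The cocycles $x$ and $y$ vanish at $[g,h]$. Now expand using $w(gh)=w(g)+gw(h)-\langle x(g),gy(h)\rangle$. ∎

For $M=M'=\bar T$ and $Z=\mathbb F$, write $B_m(x,y)=\sum_{\ell\mid m}\beta_{x,y}(\mathrm{Frob}_\ell)$. This is additive in $m$.

**Lemma 3.2.** *(a) If $m\in\mathcal S(D)$, then $W(Dm)=W(D)$, $b_{Dm}=b_D+B_m$ and $B_m(c,c)=0$.*

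*(b) Suppose $c\ne0$. Let $Y\subset H^1(G_\Sigma,\bar T)$ satisfy the conditions $L_v(1)$ at $S$, with $Y\cap P=0$. Then every linear form on $Y$ equals $B_m(c,\cdot)$ for some silent $m$ that is a square at all places of $\Sigma$.*

*Proof.* (a) Take $T'=T_D$, $G=\mathrm{Gal}(\mathbb Q(\sqrt m)/\mathbb Q)=\langle\tau\rangle$, and Bloch–Kato conditions on $\Sigma_0=S\cup\{p\mid D\}$. Write the matrix as $\mathbf M+(\tau-1)\mathbf B$. The matrices for $D$ and $Dm$ are $\mathbf M$ and $\mathbf M-2\mathbf B$. Halving and reducing modulo 2 gives the connecting maps that define $b_D$ and $b_{Dm}$. Their difference $\mathbf B\bmod 2$ is $\delta_{\chi_m}$, so Lemma 3.1 applies.

For $x=y=c$ we can inflate $w$ from $\Gamma$. The homomorphism defining $\beta$ then factors through a group of odd order, so it vanishes.

(b) For $y\in Y$ the class $c\cup y$ is locally trivial, by Lemma 2.1 and because $c\in W(1)$. Choose $w_y$ linear in $y$. Then $(y,w_y)$ is a cocycle with values in the extension $0\to\mathbb F\to E\to\bar T\to0$ defined by $c$. As $E$ is nonsplit, it has no $\Gamma$-coinvariants.

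Let $L$ be the compositum of $\mathbb Q(\bar T)$ and the maximal multiquadratic field unramified outside $\Sigma$. By Lemma 2.2, the image of $G_L$ in $\operatorname{Hom}(Y,E)$ surjects onto $\operatorname{Hom}(Y,\bar T)$. The cokernel therefore has trivial action, and so is zero. Choose $z\in G_L$ with all $y(z)=0$ and with $y\mapsto w_y(z)$ the given form. Take $m=\ell\ell'$ with Frobenius elements $\sigma$ and $\sigma z$, where $\sigma$ is silent. ∎

## 4. Interpolating the ratio of $L$-value to Selmer order

In §§4–6, $f$ has root number $+1$. So does $f\otimes\chi_D$ for every $D\in\mathcal D$.

We use [Ka, Theorems 6.6 and 9.7, Proposition 8.12]. After enlarging $S$, there are classes $z_n\in H^1(\mathbb Z[\mu_n,1/2],T)$, for squarefree $n$ prime to $S$, and a constant $\Omega\ne0$, with two properties.

**(K1)** The corestriction of $z_{n\ell}$ is $P_\ell z_n$, where $P_\ell=\det(1-\sigma_\ell^{-1}\mathrm{Frob}_\ell\mid T(-1))$ and $\sigma_\ell$ is the Frobenius in the group ring.

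**(K2)** For $D\in\mathcal D$, the image of the $\chi_D$-component of $z_D$ in $H^1(\mathbb Q_2,T)/H^1_f\simeq O$ has valuation
$$\alpha(D):=\operatorname{ord}\big(L(f\otimes\chi_D,k)/\Omega\big).$$

In Kato's notation, one takes ${}_{c,d}z_n(f,k,2k-1,a(A))$ and puts the primes dividing $cdA$ in $S$. The modular symbol in his Theorem 6.6 is then independent of $D\in\mathcal D$. It is nonzero for suitable $a,A,c,d$. To see this, average over $a$ against a character $\omega$ of the right parity with $L(f,\omega,2k-1)\neq0$ and $\omega(d)\ne1$.

**Theorem 4.1.** *There is a function $\Delta:\mathcal D\to O$ such that*
$$\alpha(D)=\operatorname{ord}\Delta(D)+s(D)\quad\text{for all }D\in\mathcal D,$$
*and whose restriction to each finite subgroup is an $O$-linear combination of characters.*

*Proof.* By compactness it suffices to construct $\Delta$ on a large finite subgroup $\mathcal C$. By [FH] we may assume that $\mathcal C$ contains some $D_0$ with $\alpha(D_0)<\infty$. Then $\mathrm{Sel}(D_0)$ is finite [Ka, Theorem 14.2]. Let $G=\mathrm{Gal}(\mathbb Q(\sqrt{\mathcal C})/\mathbb Q)$, and let $n$ be the conductor of this field. Use §3 with $\Sigma_0=S$ and $\mathcal F_v=H^1$.

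*Step 1: towers.* Fix a nonprincipal ultrafilter on the positive integers. "Almost all $j$" refers to it.

A *tower* is a family of surjections $\psi_{i,j}:G_{\mathbb Q}\to\mathbb Z/2^j$, for $1\le i\le\nu$ and $j\ge1$, with $\nu\ge2$, such that:

- each $\psi_{i,j}$ is trivial on $G_v$ for $v\in S$;
- for fixed $j$, the conductors are distinct silent primes not dividing $n$;
- $\psi_{1,j}(\mathrm{Frob}_\ell)$ is odd for every $\ell\mid n$.

Towers exist. Fix a silent $\sigma_0$ of pro-odd order; it acts trivially on every Galois pro-2 extension of $\mathbb Q$. Take a prime whose Frobenius approximates $\sigma_0$ times a product of tame inertia generators at the primes of $n$. This prime is silent and is $1$ modulo $2^{j+1}$. Modulo it, the primes of $S$ are $2^j$-th powers and the primes of $n$ are nonsquares.

Let $\Lambda=O[[\mathbb Z_2^\nu]]$, with group generators $u_1,\dots,u_\nu$. At level $j$, (C3) gives an $r\times(r+1)$ matrix over $O[G\times(\mathbb Z/2^j)^\nu]$, with $r$ independent of $j$ and of the tower. Kato's class gives a vector in its kernel. Taking ultralimits, we get a matrix $\mathbf M$ over $\Lambda[G]$ and a vector $\mathbf z\in\ker\mathbf M$. Let $\mathbf m\in\ker\mathbf M$ be the vector of signed maximal minors.

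Fix $\chi=\chi_D$ with $\mathbf m_\chi\ne0$. Then $\ker\mathbf M_\chi=\Lambda e$ for a vector $e$ whose coordinates have no common factor. In the limit, (C2) gives an exact sequence
$$0\to X_\chi\to\operatorname{coker}\mathbf M_\chi\to\bigoplus_{\ell\mid n}(T_D(-1)\otimes\Lambda)_{G_\ell}\to0 .$$
Each $\mathrm{Frob}_\ell$ has infinite order in $\mathbb Z_2^\nu$, so each $P_\ell$ is nonzero modulo 2. The summands with $\ell\mid D$ are killed by 2 and by $P_\ell$, so they are pseudo-null. Together, the others have characteristic element $E_\chi=\prod_{\ell\mid n/D}\chi(P_\ell)$. Thus, up to a unit,
$$\mathbf m_\chi=E_\chi\cdot\operatorname{char}(X_\chi)\cdot e .$$
By (K1), we have $\mathbf z_\chi\in E_\chi\Lambda e$.

*Step 2: after enlarging the tower, $X_\chi$ is pseudo-null.* Add one more sequence of characters $\psi_j$, with variable $u$, and mark the new objects with a prime. Then $e'|_{u=1}=\gamma e$ for some $\gamma\in\Lambda$, and
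$$\operatorname{char}(X_\chi)=\gamma\cdot\operatorname{char}(X'_\chi)|_{u=1}.$$
So the number of prime factors of $\operatorname{char}(X_\chi)$ never increases, and it decreases unless $e$ lifts. After finitely many enlargements, we may assume that $e$ lifts along every new sequence.

Let $\mathfrak a\subset\Lambda$ be an open ideal. For almost all $j$, the vector $e$ defines a Selmer cocycle $x$ with values in $M=T_D\otimes\Lambda/\mathfrak a$. Let $\mathcal N$ be the common kernel of $T_D$ and the $\psi_{i,j}$. We claim that, for almost all $j$, every $y$ in the dual Selmer group satisfies
$$\langle x(g),y(h)\rangle=\langle x(h),y(g)\rangle\qquad(g,h\in\mathcal N).\tag{4.1}$$

If not, then for almost all $j$, Lemma 3.1(b) shows that some $\beta_{x,y}$ is nonzero at $\sigma_0$ or at some $\sigma_0[g,h]$. Both elements fix $\mu_{2^\infty}$ and all 2-power roots of rational numbers. A prime with approximately this Frobenius is therefore the conductor of a character $\psi_j$ that is trivial at all places of $\Sigma$. By Lemma 3.1(a), $\delta_{\psi_j}x\neq0$. Then $e$ does not lift, a contradiction.

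Inertia at the conductor of $\psi_{i,j}$ contains an element acting on $M$ by $u_i$ and on $M^*$ by $u_i^{-1}$. Conjugate $g$ by this element in (4.1), and compare with (4.1) for $u_i^{-1}y$. We obtain
$$\langle(u_i^2-1)x(g),y(h)\rangle=0 .$$

By absolute irreducibility, the $\Lambda$-span of $x(\mathcal N)$ is $JM$ for an ideal $J\supset\mathfrak a$. So $(u_i^2-1)Jy$ vanishes on $\mathcal N$. By Sah's lemma, $(u_i-1)(u_i^2-1)J$ kills the class of $y$. Likewise $u_i-1$ kills the class of $x$ modulo $J$. By (C1), this means that $(u_i-1)e$ has coordinates in $J$.

Let $\mathfrak b$ be the ideal generated by the coordinates of all the vectors $(u_i-1)^2(u_i^2-1)e$. We have shown that $\mathfrak b$ kills the dual Selmer group for every $\mathfrak a$. By (C2), it kills $X_\chi$. Since $\nu\geq2$, no height one prime contains $\mathfrak b$. This proves Step 2.

*Step 3: conclusion.* Apply Step 2 to $\chi_{D_0}$. For this character, $\mathbf m_\chi$ is then a unit times $E_\chi e$, so it is nonzero modulo 2. Hence some coordinate of $\mathbf m$ is a non-zero-divisor in $(\Lambda/2)[G]$. In particular $\mathbf m_\chi\ne0$ for all $\chi$.

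Now apply Step 2 to each $\chi$ in turn. We get $\mathbf z_\chi\in\Lambda\mathbf m_\chi$ for all $\chi$, so $\mathbf z\in\Lambda[G][1/2]\,\mathbf m$. The non-zero-divisor shows that $\mathbf z\in\Lambda[G]\,\mathbf m$.

Set all $u_i=1$. Euler factors at silent primes are units, so Kato's class over $\mathbb Q(\sqrt{\mathcal C})$ equals $\Delta\mathbf m$ for some $\Delta\in O[G]$. Apply $\chi_D$ and project to $H^1(\mathbb Q_2,T)/H^1_f$.

Kato's class acquires valuation $\alpha(D)+\operatorname{ord}E_\chi$. The vector $\mathbf m$ maps to the determinant of the complex with $\mathcal F_2=H^1_f$. By (C2), this determinant has valuation
$$\operatorname{length}\mathrm{Sel}(D)+\sum_{\ell\mid n}\operatorname{length}H^2(\mathbb Q_\ell,T_D)=s(D)+\operatorname{ord}E_\chi .$$
Since $E_\chi\neq0$, we may take $\Delta(D)=\chi_D(\Delta)$. ∎

Let $v_0<\infty$ be the minimum of $\operatorname{ord}\Delta$. Call $D$ *good* if $\operatorname{ord}\Delta(D)=v_0$.

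**Lemma 4.2.** *For every $h$ there is $b$ with the following property. Given $E_j,n_{i,j}\in\mathcal D$ for $i\le b$ and $j\le h$, there is a nonempty $I\subset\{1,\dots,b\}$ such that, for each $j$, $E_j\prod_{i\in I}n_{i,j}$ is good if and only if $E_j$ is good.*

*Proof.* Characters take values $\pm1$. Hence $\Delta(E_j\prod_{i\in I}n_{i,j})=\sum_{J\subset I}c_{j,J}$ with $c_{j,J}\in2^{|J|}O$. Put $e=v_0+1$. By Ramsey's theorem, there is a set $I$ of size $2^{2e}$ on whose subsets $c_{j,J}\bmod2^e$ depends only on $j$ and $|J|$. Now use that $2^e$ divides $\binom{|I|}{i}$ for $0<i<e$. ∎

## 5. Half-integral weight forms modulo 2

Fix $D\in\mathcal D$. Call $n\in\mathcal D(D)$ *leading for $D$* if it minimises $\alpha(Dn)$. The minimum is finite by [FH].

**Proposition 5.1.**

*(a) Some element of $\mathcal S(D)$ is leading.*

*(b) If no leading $n$ has an active prime factor, then every element of $\mathcal S(D)$ is leading.*

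*(c) If no leading $n$ has two or more active prime factors, then the non-leading elements of $\mathcal S(D)$ form a coset of a subgroup, or the empty set.*

*Proof.* By Waldspurger's work there is a nonzero cusp form $g=\sum\gamma(n)q^n$ of weight $k+\frac12$, with algebraic coefficients, such that:

- its level $N'$ is divisible exactly by the primes of $S$ and of $D$, and its character has 2-power order;
- $\gamma(n)=0$ unless $n$ is a unit square at every $p\mid N'$;
- for $\ell\nmid N'$, it is an eigenvector of $T(\ell^2)$, with eigenvalue $a_\ell$ times a 2-power root of unity;
- $2\operatorname{ord}\gamma(n)=\alpha(Dn)+\mathrm{const}$ for $n\in\mathcal D(D)$.

Indeed, choose $n_0\in\mathcal D(D)$ with $\alpha(Dn_0)<\infty$. Take the theta lift of $f\otimes\chi_{Dn_0}$ for the additive character scaled by $n_0$. It has nonzero $n_0$-th coefficient and is unramified outside $N'$ [W1]. At each $p\mid N'$, average over unipotents to cut the support down to a small neighbourhood of $n_0$. Then project to a character of $\mathbb Z_p^\times$ of 2-power order and of the required parity. The last property is [W2, Corollaire 2].

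The form $g$ has bounded denominators. Scale it to be integral with nonzero reduction $\bar g$. Since $\theta\equiv1\pmod2$, this reduction is also that of $g\theta$, which has integral weight $k+1$. For $\ell\nmid N'$, the integral weight operator $T_\ell$ reduces to $U_\ell+V_\ell$. The $n$-th coefficient of $T_\ell^2\bar g$ is therefore
$$\gamma(\ell^2n)+\mathbf 1_{\ell\nmid n}\,\gamma(n)+\gamma(n/\ell^2).$$
This is the reduction of Shimura's formula for $T(\ell^2)$. Hence $T_\ell^2\bar g=a_\ell\bar g$.

Let $\mathbb T$ be the $\overline{\mathbb F}$-algebra generated by these $T_\ell$ on the Hecke span of $\bar g$. It is finite and local, and every element of its maximal ideal has square zero. It is spanned by the $T_n$ with $n$ squarefree and prime to $N'$.

Let $\varphi(\tau)$ be the first coefficient of $\tau\bar g$. Then $\varphi\ne0$, and for such $n$,
$$\varphi(T_n)\ne0\iff n\in\mathcal D(D)\text{ and }n\text{ is leading}.$$
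By Deligne and Carayol [Ca], there is $\rho:G_{\mathbb Q}\to\mathrm{SL}_2(\mathbb T)$, unramified outside $N'$, with $\operatorname{tr}\rho(\mathrm{Frob}_\ell)=T_\ell$. Its residual representation $\rho_0$ is the twist of $\bar T$ by the inverse Frobenius of $\overline{\mathbb F}$.

(a) Let $\mathbb T'$ be the span of the $T_m$ with $m$ silent. It is a subalgebra, in which the traces of silent elements are units. We use the identity
$$\operatorname{tr}\rho(\sigma)\operatorname{tr}\rho(\tau)=\operatorname{tr}\rho(\sigma\tau)+\operatorname{tr}\rho(\sigma\tau^{-1}).$$
It shows that $\operatorname{tr}\rho(\sigma)\in\mathbb T'$ whenever $\tau$ and $\sigma\tau^{\pm1}$ are silent for some $\tau$. This covers every $\sigma$ that is trivial in $\Gamma$.

If $\Gamma=\mathrm{SL}_2(\mathbb F)$ with $|\mathbb F|\ge4$, it also covers the involutions. For $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, take $\tau=\left(\begin{smallmatrix}a&1\\1&0\end{smallmatrix}\right)$ with $a\neq0,1$.

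If $\Gamma$ is dihedral, the identity puts the product of the traces of two reflections in $\mathbb T'$. Moreover every $n\in\mathcal D$ has an even number of prime factors whose Frobenius is a reflection, since the sign character is unramified outside $S$.

In both cases $T_n\in\mathbb T'$ for all $n\in\mathcal D(D)$. So $\varphi|_{\mathbb T'}\neq0$, which proves (a).

(b), (c) Let $\mathfrak a$ be the ideal generated by the traces of active elements. We claim that $\rho\equiv\rho_0\otimes\eta\pmod{\mathfrak a}$ for a character $\eta$ with $\eta^2=1$.

Modulo $\mathfrak a$, the images of the active elements span the trace zero matrices, since they do so residually. If $\sigma\in\ker\rho_0$ and $\tau$ is active, then $\sigma\tau$ is active. So $\rho(\sigma)$ is orthogonal to all trace zero matrices, and is scalar. The projectivisation of $\rho \bmod\mathfrak a$ therefore factors through $\Gamma$.

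We make it constant by induction along small extensions of the coefficient ring. Since $\det\rho=1$, and scalars congruent to 1 have square 1, each obstruction lies in the image of
$$H^1(\Gamma,\mathfrak{sl}_2/\text{scalars})\to H^1(\Gamma,\mathfrak{gl}_2/\text{scalars}).$$
Here $\mathfrak{sl}_2/\text{scalars}\simeq\bar T\otimes\overline{\mathbb F}$, so the source is $P\otimes\overline{\mathbb F}$. In the dihedral case it vanishes. Otherwise $\Gamma$ is perfect, so $\mathfrak{gl}_2/\text{scalars}$ has no invariants. The connecting map from the trivial quotient then fills the one-dimensional source. In both cases the displayed map is zero, which proves the claim.

For $m\in\mathcal S(D)$ put $\eta_m=\prod_{\ell\mid m}T_\ell/\sqrt{a_\ell}$. This defines a homomorphism $\mathcal S(D)\to\mathbb T^\times$. The character $\eta$ has order at most 2 and is unramified outside $N'$, so $\eta_m\in1+\mathfrak a$.

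By Chebotarev, $\mathfrak a^j$ is spanned by the $T_n$ with at least $j$ active prime factors. In case (b) we get $\varphi(\mathfrak a)=0$, so $\varphi(\eta_m)$ is constant, and it is nonzero by (a). In case (c) we get $\varphi(\mathfrak a^2)=0$, so $m\mapsto\varphi(\eta_m)-\varphi(1)$ is a homomorphism. ∎

**Corollary 5.2.** *For every $D\in\mathcal D$, the corank of $\mathrm{Sel}(D)$ is even.*

*Proof.* By (a) and Theorem 4.1, $\mathrm{Sel}(Dm)$ is finite for some $m\in\mathcal S(D)$. Now apply (2.1) and Lemma 3.2(a). ∎

Together with (2.1), this describes the smallest Selmer groups.

- If $r(D)=\dim P$, then $D$ is plain.
- If $r(D)=\dim P+1$, then $c\neq0$ and $b_D(c,c)=0$. Writing $W(D)=\langle c,x\rangle$, the element $D$ is plain exactly when $b_D(c,x)\ne0$.

## 6. Proof of Theorem B

We show that $1$ is good.

Let $\Pi$ be a finite set of primes outside $S$. Put $H=\bigoplus_{p\in\Pi}H^1(\mathbb Q_p,\bar T)$, with the quadratic form $\sum Q_p$. Call $n\in\mathcal D$ *neutral* if each of its prime factors has $t=1$ and is a nonzero square modulo every $p\in\Pi$. If $n$ is neutral and $E\in\mathcal D$ is supported on $\Pi$, quadratic reciprocity gives $n\in\mathcal D(E)$ and $E\in\mathcal D(n)$.

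For neutral $n$, let $R(n)$ be the space of classes satisfying $L_v(n)$ for all $v\notin\Pi$. Its image $\mathcal L(n)\subset H$ is maximal isotropic, by Poitou–Tate duality and Lemma 2.3. The space $W(En)$ is the preimage in $R(n)$ of $L(E)=\bigoplus_{p\in\Pi}L_p(E)$.

**Lemma 6.1.** *Let $n$ be neutral, let $h,h'\in H$ span an isotropic subspace, and let $b\geq1$. There are neutral products $n_i=p_ip_i'$ of distinct new primes, and classes $\xi_i,\xi_i'$, for $i\le b$, with the following properties.*

- *The class $\xi_i$ has image $h$ in $H$, is ramified at $p_i$, and satisfies $L_v(n)$ elsewhere. The same holds for $\xi'_i$, $h'$ and $p_i'$.*
- *For every nonempty $I$, with $n_I=\prod_{i\in I}n_i$, the map*
$$x\mapsto x+\langle h',x\rangle\,\xi_{\min I}+\langle h,x\rangle\,\xi'_{\max I}$$
*is an isomorphism $R(n)\to R(nn_I)$.*

*Proof.* If $t(p)=1$, then $H^1(\mathbb Q_p,\bar T)$ is a hyperbolic plane. Its only isotropic lines are the unramified line and the line $L_p(D)$ for $p\mid D$. The latter is therefore independent of $D$. Write $Q_p=f_p\partial_p$, where $\partial_p$ vanishes on the unramified line and $f_p$ on the other one. On unramified classes, $f_p$ is evaluation at Frobenius in $\bar T/(\mathrm{Frob}_p-1)\simeq\mathbb F$.

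We take all new primes with the same Frobenius in $\mathbb Q(\bar T)$, an involution. We also take them in one square class at $S$, and to be squares modulo $\Pi$. By Lemma 2.2, we can still prescribe $f_p$ on any finite-dimensional space of classes, provided it vanishes on $P$.

Choose the primes successively, with $f_{p_i}=\langle h,\cdot\rangle$ and $f_{p_i'}=\langle h',\cdot\rangle$ on $R(n)$. By Poitou–Tate duality, this is exactly the condition for the class attached to each new prime $p$ to exist with $\partial_p=1$. Denote that class by $\xi_p$.

Reciprocity for the quadratic form gives $f_p(\xi_p)=0$. Reciprocity for the cup product gives $f_p(\xi_{p'})=f_{p'}(\xi_p)$. By prescribing each new $f_p$ on the earlier classes, we arrange that
$$f_{p_i}(\xi_j)=f_{p'_i}(\xi'_j)=0,\qquad f_{p_i}(\xi_j')=f_{p_j'}(\xi_i)=\mathbf 1_{i\le j}.$$

Every element of $R(nn_I)$ has the form $x+\sum_{i\in I}(e_i\xi_i+e'_i\xi_i')$ with $x\in R(n)$. The conditions at the new primes read
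$$\sum_{j\in I,\,j\ge i}e'_j=\langle h,x\rangle,\qquad\sum_{j\in I,\,j\le i}e_j=\langle h',x\rangle\qquad(i\in I).$$
Their unique solution is the stated one. ∎

Given $E\in\mathcal D$, call $\Pi$ *large* if it contains the primes of $E$ and some other prime with $t=1$, and the kernel of $R(1)\to H$ is $P$. By Lemma 2.2, any $\Pi$ can be enlarged to be large.

**Lemma 6.2.** *If $\Pi$ is large, there is a neutral $n$ such that:*

1. *for every $E'\in\mathcal D$ supported on $\Pi$, $E'n$ is good if and only if $E'$ is good;*
2. *the kernel of $R(n)\to H$ is $P$;*
3. *$r(En)\le\dim P+1$ and $r(n)=r(En)+t(E)$.*

*Proof.* Let $U$ be the sum of the unramified subspaces at the primes of $E$. Extend $U$ to a maximal isotropic complement of $L(E)$, and choose a hyperplane $Z\supset U$ in this complement. The space $Z$ lies in two maximal isotropic subspaces, one in each family. Let $\mathcal L'$ be the one in the family of $\mathcal L(1)$.

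If $\mathcal L(n)=\mathcal L'$, then (3) holds. Indeed $\dim(\mathcal L'\cap L(E))\le1$, and $\mathcal L'$ is the sum of $U$ and a subspace supported away from $E$.

Start with $n=1$, and suppose $\mathcal L(n)\neq\mathcal L'$. Their intersection has even codimension in each. So there are $e_1,e_2\in\mathcal L(n)$ and $e'_1,e'_2\in\mathcal L'$ with $\langle e_i,e_j'\rangle=\delta_{ij}$.

Apply Lemma 6.1 with $h=e_1+e_2'$ and $h'=e_2+e_1'$. For every nonempty $I$, the space $\mathcal L(nn_I)$ is the image of $\mathcal L(n)$ under the isometry
$$x\mapsto x+\langle h',x\rangle h+\langle h,x\rangle h'.$$
This isometry fixes $\mathcal L(n)\cap\mathcal L'$ and sends $e_1,e_2$ to $e_2',e_1'$. So the intersection with $\mathcal L'$ grows by two dimensions, and (2) persists. By Lemma 4.2, we can choose $I$ so that (1) persists. Now repeat. ∎

**Proposition 6.3.** *If $m\in\mathcal S(E)$, then $E$ is good if and only if $Em$ is good.*

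*Proof.* Suppose that $\{m_0,m_1\}=\{1,m\}$, with $Em_1$ good and $Em_0$ not good. Take a large $\Pi$ containing the primes of $m$, and take $n$ from Lemma 6.2.

*Case $r(En)=\dim P$.* Put $D=En$. The element $Dm_1$ is good and plain. By (2.2) and Theorem 4.1, $m_1$ is leading for $D$, and no leading element has an active prime factor. By Proposition 5.1(b), $m_0$ is leading. So $Dm_0$ is good, a contradiction.

*Case $r(En)=\dim P+1$.* Write $W(En)=\langle c,x\rangle$. Choose an isotropic $h\in H$ with $\langle h,x\rangle=1$, and apply Lemma 6.1 with $h'=0$. Then
$$W(Enn_I)=\langle c,x_I\rangle,\qquad x_I=x+\xi'_{\max I}.$$

For $a\in\mathbb F$, Lemma 3.2(b) gives silent $m_{i,a}$, squares at all the places chosen so far, such that
$$B_{m_{i,a}}(c,x)=0,\qquad B_{m_{i,a}}(c,\xi_j')=a\delta_{ij}.$$
Put $m_{I,a}=\prod_{i\in I}m_{i,a}$. By Lemma 4.2 we can choose $I$ so that, with $D=Enn_I$, every $Dm_1m_{I,a}$ is good and no $Dm_0m_{I,a}$ is good.

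Consider the homomorphism $B:\mathcal S(D)\to\mathbb F$ given by $m'\mapsto B_{m'}(c,x_I)$. It sends $m_{I,a}$ to $a$. The twist $Dm'$ fails to be plain exactly on one fibre of $B$. Hence some $Dm_1m_{I,a}$ is good and plain.

By (2.2), the minimum of $\alpha$ on $D\cdot\mathcal D(D)$ is therefore $v_0+t(D)+2$, and no leading element has two or more active prime factors. A silent $m'$ is leading exactly when $Dm'$ is good and plain.

So the non-leading elements of $\mathcal S(D)$ contain one fibre of $B$. They also meet every fibre, since they include the $m_0m_{I,a}$. By Proposition 5.1(c) they form a coset, so they fill $\mathcal S(D)$. This contradicts Proposition 5.1(a). ∎

*Proof of Theorem B.* Choose a good $E$, and take $n$ from Lemma 6.2. Then $En$ is good. By Lemma 3.2(b) and the remarks after Corollary 5.2, there is $m\in\mathcal S(En)$ such that $Enm$ is plain. It is good by Proposition 6.3. Lemma 6.2(3) now gives
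$$\alpha(nEm)=v_0+r(En)+t(E)+t(n)=v_0+r(n)+t(n).$$

Since $Em\in\mathcal D(n)$, Proposition 5.1(a) gives $m'\in\mathcal S(n)$ with $\alpha(nm')\le v_0+r(n)+t(n)$. But $s(nm')\ge r(n)+t(n)$, so $nm'$ is good. Then $n$ is good by Proposition 6.3, and $1$ is good by Lemma 6.2(1).

Thus $\alpha(1)=v_0+\operatorname{length}\mathrm{Sel}(1)$, so $L(f,k)\neq0$ if and only if $\mathrm{Sel}(1)$ is finite. The parity statement is Corollary 5.2. ∎

## 7. Proof of Theorem C

Now $f$ has either root number, and $D$ is any squarefree integer. Put
$$r_d(D)=\dim2^{d-1}\big(\mathrm{Sel}(D)[2^d]\big).$$
This sequence decreases from $r(D)$ to the corank. If the dual of $\mathrm{Sel}(D)$ is the cokernel of a square matrix, then $r_d$ counts the elementary divisors divisible by $2^d$. Say that $D$ *drops at $d$* if $r_{d+1}(D)<r_d(D)$.

Fix $r_0$, $d\ge2$ and $\delta>0$. Put $h=d-1$ and $\eta=|\mathbb F|^{-2r_0}/10$.

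### 7.1. Counting in a box

A *box of size $n$* consists of a squarefree $D_0$ and disjoint sets $Z_1,\dots,Z_h$, each of $n$ silent primes not dividing $D_0$. We require the primes in each $Z_i$ to have the same square class at all places of $\Sigma_0=S\cup\{p\mid D_0\}$.

Put $X=\prod Z_i$, and identify a point of $X$ with the product of its coordinates. Put $\Sigma=\Sigma_0\cup\bigcup Z_i$, and let $L_\Sigma$ be the maximal multiquadratic field unramified outside $\Sigma$.

Fix a silent prime $\ell_0\notin\Sigma$. Let $\ell$ run over the silent primes with the same Frobenius as $\ell_0$ in $L_\Sigma$. All the twists $D_0x\ell$, $x\in X$, have the same space $W$. Suppose that its dimension $r$ is at most $r_0$. Call a Galois element *admissible* if it is silent and agrees with $\mathrm{Frob}_{\ell_0}$ on $L_\Sigma$.

**Proposition 7.1.** *Let $n$ be large in terms of $\mathbb F,r_0,d,\delta$. There is a Galois field $F\supset\mathbb Q(\bar T)$, unramified outside $\Sigma$ and of degree bounded in terms of $\mathbb F,r_0,d,n$, with the following property.*

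*Let $\ell$ be random. Suppose that the law of its Frobenius class in $FL_\Sigma$ is at most twice the law of the class of a uniform admissible element. Then with probability at least $1-\delta$,*
$$\#\{x:D_0x\ell\text{ drops at }d\}\ \ge\ \eta\big(\#\{x:r_d(D_0x\ell)\ge2\}-2\delta|X|\big).$$

*Proof. Step 1: the coefficient ring.* Fix $x_0\in X$. Let $G$ be the Galois group of the field generated by the $\sqrt{xx_0}$. The characters $\chi_{xx_0}$ map $O[G]$ onto
$$R=\bigotimes_i\,(O+2O^{Z_i})\subset O^X.$$

Let $X^\circ$ be the set of points that differ from $x_0$ in every coordinate. Put $I=2^hO^{X^\circ}$ and $\epsilon=h/n\le\delta$. Then $I\subset R$, and $R/I$ is $O$-free of rank $|X\setminus X^\circ|\le\epsilon|X|$. The maximal ideal $\mathfrak m$ of $R$ satisfies $\mathfrak mI\subset2I$.

Apply §3 to $T_{D_0x_0\ell_0}$, with Bloch–Kato conditions on $\Sigma_0$ and the group $G\times\langle\tau\rangle$, where $\tau$ corresponds to $\mathbb Q(\sqrt{\ell\ell_0})$. Over $R[\langle\tau\rangle]$ we get an $r\times r$ matrix $\mathbf M+(\tau-1)\mathbf B_\ell$, with $\mathbf M$ independent of $\ell$. By (C2),
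$$\mathrm{Sel}(D_0x\ell)^\vee=\operatorname{coker}\,(\mathbf M-2\mathbf B_\ell)(x).$$

Let $A$ be the quotient of $R/2$ by the entries of $\mathbf M$. These entries lie in $\mathfrak m$, so each generates an ideal of $R/2$ of dimension at most $\epsilon|X|$. Hence
$$\dim A\ge(1-r^2\epsilon)|X|.$$
Both $H^1(C(A))$ and $H^2(C(A))$ equal $A^r$, and $\mathbf B_\ell$ induces the connecting map $\delta_{\chi_{\ell\ell_0}}$. The $A$-valued pairing from (C2) identifies $H^1(C(A))$ with the $A$-dual of $H^2(C(A))$, because it does so modulo $\mathfrak m$.

*Step 2: the variation in $\ell$.* Take a column $s$ and a row $s'$ over $\mathbb F$. They define classes $y,y'\in H^1(C(A))$. By Lemma 3.1(a),
$$s'\mathbf B_\ell s=\beta_{y,y'}(\mathrm{Frob}_\ell)+\beta_{y,y'}(\mathrm{Frob}_{\ell_0})\quad\text{in }A.$$
Let $F$ be the field cut out by $\bar T$, $G$, and all these cocycles and their cochains $w$. Its degree is bounded as required.

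Suppose that the reductions of $y,y'$ in $W$ are linearly independent. Let $\mathcal N$ be the kernel of the surjection $G_{\mathbb Q}\to\Gamma\times G$. Let $K\subset A$ be the additive group generated by
$$\langle y(g),y'(g')\rangle+\langle y(g'),y'(g)\rangle\qquad(g,g'\in\mathcal N).$$
By Lemma 3.1(b), the law of $\beta_{y,y'}$ on admissible elements is invariant under translation by $K$.

We claim that *the $\mathbb F$-span of $K$ contains $\mathfrak mA$.* The $\mathbb F$-span of $(y,y')(\mathcal N)$ is stable under $\Gamma\times G$. It therefore equals $\bar T\otimes Q$ for an $A$-submodule $Q\subset A^2$. The span of $K$ is the ideal $\mathfrak c$ generated by determinants of pairs of vectors of $Q$.

By Lemma 2.2, and since $\dim P\le1$, the module $Q$ contains a unimodular vector. After changing $(y,y')$ by an element of $\mathrm{GL}_2(A)$, we may assume $(0,1)\in Q$. Then $\mathfrak c$ is the first projection of $Q$. So $y\bmod\mathfrak c$ vanishes on $\mathcal N$, and by Sah's lemma its class is killed by $\mathfrak m$. As $y$ is a unimodular vector of $A^r$, (C1) gives $\mathfrak mA\subset\mathfrak c$. This proves the claim.

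Now let $X'\subset X^\circ$. The quotient of $A$ by the image of $2^hO^{X^\circ\setminus X'}$ has dimension at least $|X'|-r^2\epsilon|X|$. The image of $K$ spans a subspace of codimension at most one in it. So $s'\mathbf B_\ell s$ takes any given value in this quotient with probability at most
$$4\cdot2^{-|X'|+r^2\epsilon|X|}.\tag{7.1}$$

*Step 3: the count.* Fix representatives $\mathbf B'$ for the $r\times r$ matrices over $R$ modulo $I+2^dR$. There are at most $|\mathbb F|^{dr^2\epsilon|X|}$ of them. Write
$$\mathbf B_\ell\equiv\mathbf B'+2^h\mathbf B''\pmod{2^dR},$$
where $\mathbf B''$ is a matrix of functions on $X^\circ$. Put $\mathbf M'=\mathbf M-2\mathbf B'$. For $x\in X^\circ$, the matrix of $D_0x\ell$ is congruent to $\mathbf M'(x)-2^d\mathbf B''(x)$ modulo $2^{d+1}$.

The set $X_1=\{x\in X^\circ:r_d\ge2\}$ therefore depends only on $\mathbf B'$. If $|X_1|<\delta|X|$, the required inequality is trivial. So assume $|X_1|\ge\delta|X|$.

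For each $x\in X_1$, choose a column $v$ and a row $v'$ with
$$\mathbf M'(x)v\equiv0,\qquad v'\mathbf M'(x)\equiv0\pmod{2^d},$$
whose reductions define independent elements of $W$. This is possible because $r_d\ge2$. One pair $(s,s')$ of reductions occurs on a subset $X_2\subset X_1$ with $|X_2|\ge|\mathbb F|^{-2r}|X_1|$. All these choices depend only on $\mathbf B'$.

Suppose that $x\in X_2$ does not drop at $d$. Then no elementary divisor of its matrix has valuation exactly $d$. The Smith normal form gives
$$v'\big(\mathbf M'(x)-2^d\mathbf B''(x)\big)v\equiv0\pmod{2^{d+1}}.$$
So $s'\mathbf B''(x)s\bmod2$ is determined by $\mathbf B'$.

If fewer than $|X_2|/10$ points drop, this holds on a set $X'\subset X_2$ with $|X'|\ge0.9|X_2|$. There are at most $2^{|X_2|/2}$ such sets. Summing (7.1) over $X'$ and $\mathbf B'$, the probability of failure is at most
$$4\,|\mathbb F|^{dr^2\epsilon|X|}\;2^{(r^2\epsilon-4\eta\delta)|X|}.$$
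This is less than $\delta$ when $n$ is large. ∎

### 7.2. From boxes to natural density

We use two analytic results.

**(A1)** [Sm2, Theorem 2.6] *The average of $\#W(D)$ over $|D|\le Y$ is bounded.* Smith bounds this average after division by the largest Tamagawa ratio attached to a $G_{\mathbb Q}$-stable subgroup of $\bar T$. By (H), the only such subgroups are $0$ and $\bar T$, and both ratios equal 1.

**(A2)** [LS, Theorem 1.9] *Given $b$ and $\epsilon>0$, there are $c_1,c_2>0$ and a set of exceptional fields, of which $O(Y^\epsilon)$ have absolute discriminant at most $Y$, with the following property. For every other Galois field $F\ne\mathbb Q$ of degree at most $b$, and every faithful irreducible character $\xi$ of its Galois group,*
$$\sum_{p\le y}\xi(\mathrm{Frob}_p)\ll y\,e^{-c_1\sqrt{\log y}}\qquad\text{for }y\ge(\log|\operatorname{disc}F|)^{c_2}.$$

*A random box.* Let $Y\to\infty$. For $1\le i\le d$, consider the silent primes $p$ with
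$$\tfrac14+\tfrac{i-1}{4d}<\frac{\log\log p}{\log\log Y}\le\tfrac14+\tfrac i{4d}.$$
Their reciprocal sum tends to infinity. Cut each range into intervals $(y,y']$ with $y'/y-1\asymp1/\log Y$. Make the following random choices.

1. Choose one interval $J_i=(y_i,y_i']$ in each range, with probability proportional to the reciprocal sum of its silent primes.
2. Choose $\ell_i$ uniformly among the silent primes of $J_i$.
3. Choose $D_0$ uniformly among the squarefree integers with $|D_0|\le Y/\prod y_i'$.

The law of $D=D_0\ell_1\cdots\ell_d$ is within $o(1)$, in total variation, of the uniform law on squarefree $|D|\le Y$. Indeed, for $|D|\le(1-o(1))Y$ its relative density is asymptotic to a product of $d$ factors. The $i$-th factor is the number of silent prime divisors of $D$ in the $i$-th range, divided by the reciprocal sum for that range. By Turán–Kubilius, each factor tends to 1 in probability.

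For $i\le h$, add to $\ell_i$ another $n-1$ independent uniform silent primes of $J_i$ with the same square class at $\Sigma_0$. With probability $1-o(1)$, the integer $D_0$ has at most $2\log\log Y$ prime factors. There are then only $(\log Y)^{O(1)}$ square classes, so with probability $1-o(1)$ we obtain a box of size $n$. By symmetry, each $D_0x\ell_d$ has the same law as $D$.

*Exceptional fields.* Let $b$ be twice the degree bound in Proposition 7.1, and put $\vartheta=1/(hn+1)$. Consider a Galois field of degree at most $b$, and let $\mathfrak r$ be the product of its ramified primes. Its discriminant is $\ll\mathfrak r^b$.

If the field is unramified outside $\Sigma$, then $\mathfrak r$ has a divisor $u\gg\mathfrak r^\vartheta$ that divides $D_0$ or is a prime of the box. For a given $u$ this has probability $O(1/u)$. So the field is unramified outside $\Sigma$ with probability $\ll|\operatorname{disc}|^{-\vartheta/(2b)}$.

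Take $\epsilon<\vartheta/(2b)$ in (A2). Then these probabilities have a convergent sum over the exceptional fields. With probability at least $1-\delta$, every exceptional field unramified outside $\Sigma$ therefore belongs to a fixed finite list. For the fields on that list, the usual Chebotarev theorem gives the same estimate.

*Equidistribution of $\ell_d$.* Condition on such a box, on $J_d$, and on the Frobenius of $\ell_d$ in $L_\Sigma$. Suppose $r\le r_0$, and let $F$ be the field of Proposition 7.1.

Every nontrivial irreducible character of $\mathrm{Gal}(FL_\Sigma/\mathbb Q)$ is a faithful character of a field of degree at most $b$ that is unramified outside $\Sigma$. That field has log-discriminant $O(\log Y)$. So the character sum over $J_d$ is $O(y_d\exp(-c_1(\log Y)^{1/8}))$.

Since $[FL_\Sigma:\mathbb Q]\le(\log Y)^{O(1)}$, the Chebotarev asymptotic holds in $J_d$ with relative error $o(1)$. Hence Proposition 7.1 applies to $\ell=\ell_d$.

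*Conclusion.* Average the inequality of Proposition 7.1, and let $\delta\to0$. For uniform squarefree $|D|\le Y$ and every fixed $d\geq2$, we get
$$\Pr(r\le r_0,\ D\text{ drops at }d)\ \ge\ \eta\,\Pr(r\le r_0,\ \operatorname{corank}\ge2)-o(1).$$

A twist with $r\le r_0$ drops at most $r_0$ times, and $\eta$ does not depend on $d$. Summing over arbitrarily many $d$ shows that $\Pr(r\le r_0,\ \operatorname{corank}\ge2)\to0$. By (A1), $\Pr(r>r_0)=O(2^{-r_0})$. Letting $r_0\to\infty$ proves Theorem C, and with it Theorem A. ∎
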